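\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}

\newcommand{\Pm}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{observ}[theo]{Observation}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{Assum}{Assumption}
\numberwithin{equation}{section}

\title{Exponential stability of the nonlinear filter}
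\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nonlinear filter of a hidden Markov model forgets its initial condition exponentially fast whenever the signal is geometrically ergodic and the observation density is strictly positive. Under these hypotheses stability was known, by a theorem of van Handel, but without a rate. Our result also covers signals which mix only in a Wasserstein sense. For observations which may be degenerate, we show that stability implies exponential stability. As a corollary, the law of the filter converges exponentially fast to equilibrium. We treat three examples: finite hidden Markov models, continuous-time signals observed in white noise, and the two-dimensional Navier--Stokes equations with hypoelliptic random forcing. In the first, we show that the block approximations to the entropy rate converge exponentially fast for every model. The proof regards the filter as an absorbed Markov process conditioned on survival, and starts from Tough's time-reversal approach to quasi-stationarity.
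\end{abstract}

\section{Introduction}

An ergodic Markov chain $(X_n)_{n\geq0}$ forgets its initial condition, and theorems of Harris type say when it does so exponentially fast. Suppose that the chain, now called the signal, is seen only through noisy observations $Y_1,Y_2,\ldots$. Its law is then replaced by the nonlinear filter
\[
\Pi^\mu_n=\Pm_\mu(X_n\in\cdot\mid Y_1,\ldots,Y_n).
\]
The initial law $\mu$ is rarely known, so one needs $\Pi^\mu_n$ and $\Pi^\nu_n$, computed from the same observations, to merge as $n\to\infty$. This property is called stability. We ask whether the filter inherits exponential forgetting from the signal.

The long-time behaviour of the filter was first studied by Blackwell \cite{Bla} and Kunita \cite{Kun}, and its stability by Ocone and Pardoux \cite{OP}. An example of Kaijser \cite{Kai} shows that ergodicity of the signal does not suffice when the observations are noiseless. For non-degenerate observations, a gap in Kunita's argument was pointed out in \cite{BCL}. The qualitative problem was solved by van Handel \cite{vH}, who proved stability whenever the signal is ergodic in total variation and the observation density is strictly positive. Tong and van Handel \cite{TvH} extended this to infinite-dimensional signals. These theorems give no rate of convergence.

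Exponential rates have been obtained under additional hypotheses. These include two-sided bounds on the transition density \cite{AZ,DMG}, a uniform one-sided bound \cite{CL}, sufficiently accurate observations \cite{BO}, and convexity \cite{Sta,Whi}. The results closest to ours are those of Kleptsyna and Veretennikov \cite{KV}, of Douc, Fort, Moulines and Priouret \cite{DFMP}, and of Gerber and Whiteley \cite{GW}. They combine local two-sided bounds on the transition density with a recurrence condition, and with further restrictions on the form of the model or the size of the likelihood. To our knowledge it has remained open whether geometric ergodicity suffices under van Handel's hypothesis on the observations, and no rate has been available for the stochastic Navier--Stokes equations. We answer the first question affirmatively, and obtain an exponential rate in the second setting.

Throughout, the signal has a Polish state space $\chi$, a transition kernel $P$ and a stationary distribution $\pi$. The observations take values in a standard Borel space $\calY$ carrying a probability measure $\vartheta$. Given the signal they are independent, and $Y_n$ has law $g(X_n,y)\vartheta(dy)$, where $g:\chi\times\calY\to[0,\infty)$ is Borel. The hypothesis of \cite{vH} on the observations is the following.

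\renewcommand{\theAssum}{N}
\begin{Assum}[Non-degeneracy]\label{N}
We have $g(x,y)>0$ for all $x\in\chi$ and $y\in\calY$.
\end{Assum}

The paper contains the following results.
\begin{enumerate}
\item Theorem \ref{thm:main} gives exponential stability under Assumption \ref{N} for every geometrically ergodic signal. No bound or moment condition is placed on $g$, and the two initial laws may be mutually singular. The theorem also covers signals which mix exponentially in a weighted Wasserstein sense.
\item Theorem \ref{thm:self} drops Assumption \ref{N}. For the same signals, a filter which is stable at all is exponentially stable.
\item Corollary \ref{cor:erg} gives exponential convergence of the law of the measure-valued process $\Pi^\mu_n$.
\item Theorem \ref{thm:finite} gives exponential convergence of $H(Y_{n+1}\mid Y_1,\ldots,Y_n)$ to the entropy rate for every finite hidden Markov model. This removes the hypotheses of Birch \cite{Bir} and Travers \cite{Tra}.
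\item Theorems \ref{thm:cts} and \ref{thm:NS} treat observations in white noise and the stochastic Navier--Stokes equations.
\end{enumerate}

Our starting point is the work of Tough \cite{Tough} on an absorbed Markov process with a quasi-stationary distribution. There, densities with respect to the quasi-stationary distribution are transported by a reverse kernel. This kernel has constant mass, so that absorption disappears from the problem. Its mixing is deduced from a Dobrushin condition on a more tractable adjoint kernel. The outcome is Perron--Frobenius behaviour: the normalised semigroup approaches an operator of rank one.

The filter has the same structure. Put
\[
K_y(x,dx'):=P(x,dx')g(x',y),\qquad K_{i:j}:=K_{y_i}\cdots K_{y_j}.
\]
Then $\Pi^\mu_n$ is the normalisation of $\mu K_{1:n}$. It can be read as the law of a process conditioned on survival, with survival weights $g(\cdot,y_j)$, and $\Pi^\pi_n$ takes the place of the quasi-stationary distribution. The reverse kernel $R$, defined by
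\begin{equation}\label{eq:reverse}
\pi(dx)K_{1:n}(x,dx')=(\pi K_{1:n})(dx')R(x',dx),
\end{equation}
has mass one and transports densities. The adjoint kernel is the time-reversal $\tilde P$ of the signal. In filtering theory, the kernel $R$ has been used before in \cite{BCL,CL}, and time-reversal in \cite{vH}.

Two difficulties arise. First, $\tilde P$ satisfies a Dobrushin condition only on average, and $g$ is merely positive. We transfer mixing from $\tilde P$ to $R$ by a short martingale argument, which yields Perron--Frobenius behaviour without a rate. (For signals mixing in a Wasserstein sense, the same argument is run forwards in time.) Second, a rate has to be recovered. We do this by splitting each block of the product $K_{1:n}$ into a rank one part and a small part, and expanding the exterior square. Exterior squares were used for filters by Atar and Zeitouni \cite{AZ}, and pairs of signals in \cite{KV,DFMP}. The idea of upgrading qualitative decay of an averaged exterior square to exponential decay appears, for finite-dimensional quantum trajectories, in \cite{BFPP}. Because the first step is qualitative, our rates are not explicit.

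\subsection*{Structure of the paper}

Section \ref{sec:results} contains the main statements. Section \ref{sec:rank} introduces a rank one condition and states its consequences, which are proved in Section \ref{sec:rankproof}. In Section \ref{sec:proof} we verify this condition and deduce the main results. Sections \ref{sec:finite}--\ref{sec:NS} treat the examples, and a measurability lemma is proved in the appendix.

\section{Statement of results}\label{sec:results}

\subsection*{Notation, definitions and background}

Under $\Pm_\mu$ the signal has initial law $\mu$, and $Q_\mu$ denotes the law of $(Y_n)_{n\geq1}$. The map $\mu\mapsto Q_\mu$ extends linearly to signed measures. Under $\Pm_\pi$ we take $(X_n,Y_n)$ to be a stationary sequence indexed by $\Zm$. We write $Y_{i:j}=(Y_i,\ldots,Y_j)$, and $\|v\|_{\TV}=|v|(\chi)$.

The density of $Y_{1:n}$ under $\Pm_\mu$ with respect to $\vartheta^n$ is $Z^\mu_n:=\mu K_{1:n}1$. We set
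\[
\Pi^\mu_n:=\mu K_{1:n}/Z^\mu_n\quad\text{if }0<Z^\mu_n<\infty,\qquad \Pi^\mu_n:=\pi\quad\text{otherwise}.
\]
These are functions of $\by=(y_1,\ldots,y_n)$. As random variables they are evaluated at $Y_{1:n}$, unless another argument is shown. A superscript $x$ stands for $\delta_x$. Thus $\Pi^{X_0}_n$ is the conditional law of $X_n$ given $X_0$ and $Y_{1:n}$.

We fix a weight $V:\chi\to[1,\infty)$ and a metric $d$, in one of two settings:
\begin{itemize}
\item[(TV)] $V$ is Borel, and $d(x,x')=2$ whenever $x\neq x'$;
\item[(W)] $V$ is continuous, and $d$ induces the topology of $\chi$.
\end{itemize}
For Borel $f$ we define
\[
|f|_V:=\sup_x\frac{|f(x)|}{V(x)},\qquad [f]:=\sup_{x\neq x'}\frac{|f(x)-f(x')|}{d(x,x')\,(V(x)\vee V(x'))},\qquad \|f\|:=|f|_V\vee[f].
\]
Let $\calM_V$ be the space of signed measures $v$ with $|v|(V)<\infty$, and $\calP_V$ the set of probability measures in $\calM_V$. We put
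\[
\|v\|_*:=\sup\{v(f):\|f\|\leq1\}.
\]
This dominates the norm $\|v\|_{\BL}$, in which the supremum is over functions that are bounded by $1$ and $1$-Lipschitz for $d$. In setting (TV) we have $\|f\|=|f|_V$, $\|v\|_*=|v|(V)$ and $\|v\|_{\BL}=\|v\|_{\TV}$. The next lemma, proved in the appendix, ensures that the norms appearing below are measurable.

\begin{lem}\label{lem:D}
There is a countable family $\calD=-\calD\subseteq\{f:\|f\|\leq1\}$, containing $1$, such that $\|v\|_*=\sup_{f\in\calD}v(f)$ for all $v\in\calM_V$.
\end{lem}

\renewcommand{\theAssum}{G}
\begin{Assum}[Geometric ergodicity]\label{G}
We have $\pi(V)<\infty$. There are $C_1\geq1$, $\gamma>0$, $\alpha\in(0,1)$ and $L<\infty$ such that, for all $n\geq0$, all $f$ with $\|f\|<\infty$ and all $x,x'\in\chi$,
\begin{gather}
P^nV\leq C_1V,\qquad |P^nf-\pi(f)|_V\leq C_1e^{-\gamma n}\|f\|,\label{eq:G1}\\
[Pf]\leq\alpha[f]+C_1|f|_V,\label{eq:G2}\\
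\int|g(x,y)-g(x',y)|\,\vartheta(dy)\leq L\,d(x,x').\label{eq:G3}
\end{gather}
\end{Assum}

In setting (TV), \eqref{eq:G2} follows from \eqref{eq:G1}, and \eqref{eq:G3} always holds with $L=1$. Assumption \ref{G} then says only that the signal is $V$-uniformly ergodic. Every geometrically ergodic chain has this property for some $V$, after restriction to an absorbing set of full measure \cite[Chapters 15 and 16]{MT}.

In setting (W), the laws $P^n(x,\cdot)$ may be mutually singular for all $n$. For instance, \eqref{eq:G1} and \eqref{eq:G2} hold with $V=1$ if $d$ is bounded and $P$ is a strict contraction for the associated Wasserstein distance. Condition \eqref{eq:G3} holds when a Lipschitz function of the signal is observed in non-degenerate Gaussian noise.

\subsection*{Exponential stability for non-degenerate observations}

\begin{theo}\label{thm:main}
Suppose that Assumptions \ref{G} and \ref{N} hold. Then there are $c>0$ and $C<\infty$ such that, for all $\mu,\nu\in\calP_V$ and every probability measure $\lambda$ on $\chi$,
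\begin{equation}\label{eq:as}
\limsup_{n\to\infty}\frac1n\log\|\Pi^\mu_n-\Pi^\nu_n\|_*\leq-c\qquad\Pm_\lambda\text{-almost surely},
\end{equation}
and
\begin{equation}\label{eq:mean}
\E_\nu\big[\|\Pi^{X_0}_n-\Pi^\nu_n\|_*\wedge1\big]\leq C\nu(V)e^{-cn}\qquad\text{for all }n\geq0.
\end{equation}
\end{theo}

In \eqref{eq:as} neither filter need start from the true initial law $\lambda$. Geometric ergodicity cannot be dispensed with, since $\Pi^\mu_n=\mu P^n$ when $g=1$. Kaijser's example shows that Assumption \ref{N} cannot simply be omitted either.

\subsection*{Exponential stability for arbitrary observations}

Without Assumption \ref{N} the filter may be unstable, but it cannot be stable at a subexponential rate.

\begin{theo}\label{thm:self}
Suppose that Assumption \ref{G} holds, and that $\|\Pi^{X_0}_n-\Pi^\pi_n\|_*\to0$ in $\Pm_\pi$-probability. Then there are $c>0$ and $C<\infty$ such that \eqref{eq:mean} holds for all $\nu\in\calP_V$, and \eqref{eq:as} holds whenever $\mu,\nu\in\calP_V$, $Q_\lambda\ll Q_\mu$ and $Q_\lambda\ll Q_\nu$. In particular \eqref{eq:as} holds when $\lambda=\mu\ll\nu$.
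\end{theo}

\subsection*{Application to the ergodicity of the filter}

Let $\Pi_\infty:=\Pm_\pi(X_0\in\cdot\mid Y_j,\ j\leq0)$. Its law is the stationary measure of the filter studied in \cite{Bla,Kun}.

\begin{cor}\label{cor:erg}
Under the hypotheses of Theorem \ref{thm:main} or of Theorem \ref{thm:self}, there are $c>0$ and $C<\infty$ such that
\[
\big|\E_\mu\Psi(\Pi^\mu_n)-\E_\pi\Psi(\Pi_\infty)\big|\leq C\mu(V)e^{-cn}
\]
for all $n\geq0$, all $\mu\in\calP_V$, and all measurable $\Psi$ which are bounded by $1$ and $1$-Lipschitz for $\|\cdot\|_{\BL}$.
\end{cor}

\section{The rank one condition and its consequences}\label{sec:rank}

In this section and the next we do not impose Assumption \ref{G} or Assumption \ref{N}, and suppose only that $PV/V$ is bounded. We allow $\calD=-\calD$ to be any countable family of Borel functions which contains $1$ and satisfies $|f|\leq V$ for all $f\in\calD$. Then $\|v\|_*:=\sup_{f\in\calD}v(f)$ is a seminorm on $\calM_V$. We write $\dist(v,\Rm a):=\inf_{t\in\Rm}\|v-ta\|_*$.

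For $v\in\calM_V$ we have $\int|v|K_{1:n}V\,d\vartheta^n=|v|P^nV<\infty$, so that $vK_{1:n}\in\calM_V$ for almost every $\by$. By Fubini's theorem, the same holds for each of the finitely many measures arising in any computation below. We ignore the exceptional null sets.

\begin{defin}
A rank one field on $\calY^m$ is a family of maps $J_\by v=v(h_\by)b_\by$, where $h_\by\in\calD$ and $b_\by\in\calM_V$ depend measurably on $\by\in\calY^m$, and $\|b_\by\|_*\leq2$.
\end{defin}

\begin{observ}\label{obs}
For every measurable family $a_\by\in\calM_V$ there is a rank one field such that
\[
\|(I-J_\by)v\|_*\leq3\dist(v,\Rm a_\by)\qquad\text{for all }v\in\calM_V.
\]
\end{observ}

Indeed, if $\|a_\by\|_*=0$ we take $b_\by=0$. Otherwise we let $h_\by$ be the first element of $\calD$ with $a_\by(h_\by)\geq\|a_\by\|_*/2$, and put $b_\by:=a_\by/a_\by(h_\by)$. Then $I-J_\by$ annihilates $a_\by$ and has norm at most $3$.

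\renewcommand{\theAssum}{R}
\begin{Assum}[Rank one condition]\label{R}
There are $C_0\geq1$, $m\geq1$ and a rank one field $J$ on $\calY^m$ such that, for all $v\in\calM_V$ and $n\geq0$,
\begin{align}
\int\|vK_{1:n}\|_*\,d\vartheta^n&\leq C_0\|v\|_*,\label{eq:R1}\\
\int\|(I-J)(vK_{1:m})\|_*\,d\vartheta^m&\leq2^{-11}C_0^{-3}\|v\|_*.\label{eq:R2}
\end{align}
\end{Assum}

Condition \eqref{eq:R2} is Perron--Frobenius behaviour over a single time horizon. In both conditions $v$ is fixed before the observations are averaged. Nothing is asked of the operator norm of an individual $K_y$, and this is why no bound on $g$ is needed.

\begin{theo}\label{thm:rank}
Suppose that Assumption \ref{R} holds. Then \eqref{eq:mean} holds for all $\nu\in\calP_V$, with $C=6C_0$ and $c=m^{-1}\log2$. With the same $c$, \eqref{eq:as} holds whenever $\mu,\nu\in\calP_V$, $Q_\lambda\ll Q_\mu$ and $Q_\lambda\ll Q_\nu$.
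\end{theo}

\section{Proof of the results of Section \ref{sec:rank}}\label{sec:rankproof}

Put $\varepsilon:=2^{-11}C_0^{-3}$, fix $n$, and let $N:=\lfloor n/m\rfloor$. For $1\leq j\leq N$ let $J_j$ be the field $J$ evaluated at the $j$th block $(y_{(j-1)m+1},\ldots,y_{jm})$. We define
\[
T_jv:=vK_{(j-1)m+1:jm},\qquad A_j:=J_jT_j,\qquad B_j:=T_j-A_j.
\]
We also put $T_{N+1}v:=vK_{Nm+1:n}$, an empty product being the identity. For $S\subseteq\{1,\ldots,N\}$ let $M_S:=T_{N+1}M_N\cdots M_1$, where $M_j=B_j$ if $j\in S$ and $M_j=A_j$ otherwise. Finally, set
\[
F(v):=\sum_S\|M_Sv\|_*,\qquad G(v):=\sum_{|S|\geq N/2}\|M_Sv\|_*.
\]

\medskip\noindent\underline{Step 1}

The maps $A_j$ and $B_j$ depend only on the $j$th block. Averaged over this block, $\|A_jv\|_*$ is at most $2C_0\|v\|_*$ and $\|B_jv\|_*$ is at most $\varepsilon\|v\|_*$. Integrating over the blocks from last to first gives
\[
\int\|M_Sv\|_*\,d\vartheta^n\leq C_0(2C_0)^{N-|S|}\varepsilon^{|S|}\|v\|_*.
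\]
There are $2^N$ sets $S$, and $\varepsilon\leq2C_0$. Since $2\sqrt{2C_0\varepsilon}=(16C_0)^{-1}$, we obtain
\begin{equation}\label{eq:FG}
\int F(v)\,d\vartheta^n\leq C_0(4C_0)^N\|v\|_*,\qquad \int G(v)\,d\vartheta^n\leq C_0(16C_0)^{-N}\|v\|_*.
\end{equation}

\medskip\noindent\underline{Step 2}

The measures $A_jv$ and $A_jw$ are multiples of the same measure. Hence every antisymmetric bilinear form $\Omega$ satisfies
\begin{equation}\label{eq:cancel}
\Omega(T_jv,T_jw)=\Omega(A_jv,B_jw)+\Omega(B_jv,A_jw)+\Omega(B_jv,B_jw).
\end{equation}
For $f\in\calD$ let $\Omega_f(v,w):=v(f)w(1)-v(1)w(f)$. We apply \eqref{eq:cancel} successively for $j=1,\ldots,N$, to each term produced so far. At stage $j$ we use the antisymmetric form $\Omega_f(T_{N+1}\cdots T_{j+1}\,\cdot\,,\,T_{N+1}\cdots T_{j+1}\,\cdot\,)$. The result is
\[
\Omega_f(vK_{1:n},wK_{1:n})=\sum_{S\cup S'=\{1,\ldots,N\}}\Omega_f(M_Sv,M_{S'}w).
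\]
In each term, one of $S$ and $S'$ has at least $N/2$ elements. As $|\Omega_f(v,w)|\leq2\|v\|_*\|w\|_*$, it follows that
\begin{equation}\label{eq:wedge}
\sup_{f\in\calD}\Omega_f(vK_{1:n},wK_{1:n})\leq2F(v)G(w)+2G(v)F(w).
\end{equation}

\medskip\noindent\underline{Step 3}

For $\mu,\nu\in\calP_V$ we define
\[
\Delta_n(\mu,\nu):=\int\big\|Z^\nu_n\,\delta_xK_{1:n}-Z^x_n\,\nu K_{1:n}\big\|_*\,\mu(dx).
\]
Put $\bar F:=\int F(\delta_x)\mu(dx)$ and $\bar G:=\int G(\delta_x)\mu(dx)$. By \eqref{eq:wedge}, $\Delta_n(\mu,\nu)\leq2\bar FG(\nu)+2\bar GF(\nu)$. We have $\|\delta_x\|_*\leq V(x)$ and $\|\nu\|_*\leq\nu(V)$. The Cauchy--Schwarz inequality and \eqref{eq:FG} therefore give
\begin{equation}\label{eq:key}
\int\Delta_n(\mu,\nu)^{1/2}\,d\vartheta^n\leq2\sqrt2\,C_02^{-N}\sqrt{\mu(V)\nu(V)}\leq6C_0e^{-cn}\sqrt{\mu(V)\nu(V)}.
\end{equation}

Under $\Pm_\nu$ the pair $(X_0,Y_{1:n})$ has law $Z^x_n(\by)\nu(dx)\vartheta^n(d\by)$. Consequently
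\[
\E_\nu\big[\|\Pi^{X_0}_n-\Pi^\nu_n\|_*\wedge1\big]\leq\int_{\{Z^\nu_n>0\}}\Big(Z^\nu_n\wedge\frac{\Delta_n(\nu,\nu)}{Z^\nu_n}\Big)d\vartheta^n\leq\int\Delta_n(\nu,\nu)^{1/2}\,d\vartheta^n,
\]
and \eqref{eq:mean} follows from \eqref{eq:key}.

Now suppose that $Q_\lambda\ll Q_\mu$ and $Q_\lambda\ll Q_\nu$. The ratio $Z^\lambda_n/Z^\mu_n$ is a non-negative supermartingale under $Q_\mu$. It is thus bounded in $n$ almost surely under $Q_\mu$, and hence under $Q_\lambda$. The same holds for $Z^\lambda_n/Z^\nu_n$. The $\Pm_\lambda$-expectation of $\Delta_n(\mu,\nu)^{1/2}/Z^\lambda_n$ is at most the left side of \eqref{eq:key}. By Markov's inequality and the Borel--Cantelli lemma, this quotient is almost surely at most $n^2e^{-cn}$ for all large $n$. Since
\[
\|\Pi^\mu_n-\Pi^\nu_n\|_*\leq\frac{\Delta_n(\mu,\nu)}{Z^\mu_nZ^\nu_n}=\frac{\Delta_n(\mu,\nu)}{(Z^\lambda_n)^2}\cdot\frac{Z^\lambda_n}{Z^\mu_n}\cdot\frac{Z^\lambda_n}{Z^\nu_n},
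\]
we obtain \eqref{eq:as}. This proves Theorem \ref{thm:rank}. \qed

\section{Proof of the results of Section \ref{sec:results}}\label{sec:proof}

We return to the norms of Section \ref{sec:results}, with $\calD$ given by Lemma \ref{lem:D}. We state five propositions, prove them in order, and then combine them with Theorem \ref{thm:rank}. The first two reduce Assumption \ref{R} to the following qualitative property, in which the infimum is over all $m\geq1$ and all measurable families $a:\calY^m\to\calM_V$:
\begin{equation}\label{eq:PF}
\inf_{m,a}\iint\dist(\delta_xK_{1:m},\Rm a_\by)\,\vartheta^m(d\by)\,\pi(dx)=0.
\end{equation}

\begin{prop}\label{prop:bound}
Under Assumption \ref{G}, \eqref{eq:R1} holds with $C_0:=1+C_1(L+C_1)/(1-\alpha)$.
\end{prop}

\begin{prop}\label{prop:unif}
Assumption \ref{G} and \eqref{eq:PF} together imply Assumption \ref{R}.
\end{prop}

The third proposition allows us to discard any fixed number of initial observations. It does not use Assumption \ref{G}, so it applies to every kernel with stationary distribution $\pi$. For bounded Borel $f$ and $0\leq k<n$ we put
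\[
\rho_f(k,n):=\E_\pi\big|\E_\pi[f(X_n)\mid X_0,Y_{k+1:n}]-\E_\pi[f(X_n)\mid Y_{k+1:n}]\big|.
\]

\begin{prop}\label{prop:discard}
Under Assumption \ref{N}, for every $k\geq1$,
\begin{equation}\label{eq:discard}
\limsup_{n\to\infty}\rho_f(0,n)\leq2\limsup_{n\to\infty}\rho_f(k,n).
\end{equation}
Moreover, with $v_x:=\delta_xP^k-\pi$,
\begin{equation}\label{eq:gap}
\rho_f(k,k+n)\leq\iint\big(|v_xK_{1:n}f|+\|f\|_\infty|v_xK_{1:n}1|\big)\,d\vartheta^n\,\pi(dx).
\end{equation}
\end{prop}

The last two propositions are versions of qualitative results in \cite{vH,TvH}. We prove them directly in the form that we need.

\begin{prop}\label{prop:PF}
Assumptions \ref{G} and \ref{N} imply \eqref{eq:PF}.
\end{prop}

\begin{prop}\label{prop:equiv}
Under Assumptions \ref{G} and \ref{N}, $Q_\lambda$ is equivalent to $Q_\pi$ for every probability measure $\lambda$.
\end{prop}

\subsection*{Proof of Proposition \ref{prop:bound}}

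Let $(f_y)_{y\in\calY}$ be a jointly measurable family with $[f_y]\leq s$ and $|f_y|_V\leq t$. Put $u(x):=\int g(x,y)f_y(x)\vartheta(dy)$. Then $|u|_V\leq t$, and
\[
|u(x)-u(x')|\leq\int g(x,y)|f_y(x)-f_y(x')|\,\vartheta(dy)+\int|g(x,y)-g(x',y)|\,|f_y(x')|\,\vartheta(dy).
\]
By \eqref{eq:G3}, $[u]\leq s+Lt$. By \eqref{eq:G2}, the function $\int K_yf_y\,\vartheta(dy)=Pu$ satisfies $[Pu]\leq\alpha s+(L+C_1)t$.

Now let $(f_\by)_{\by\in\calY^n}$ be jointly measurable with $\|f_\by\|\leq1$. For $0\leq j\leq n$ we define
\begin{equation}\label{eq:uj}
u_j:=\int K_{n-j+1:n}f_\by\;\vartheta(dy_{n-j+1})\cdots\vartheta(dy_n).
\end{equation}
This is a function on $\chi$ depending on the parameters $y_1,\ldots,y_{n-j}$. Let $s_j$ and $t_j$ be the suprema of $[u_j]$ and $|u_j|_V$ over these parameters. We have just shown that
\begin{equation}\label{eq:rec}
s_{j+1}\leq\alpha s_j+(L+C_1)t_j.
\end{equation}
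Since $|u_j|\leq P^jV$, we have $t_j\leq C_1$. As $s_0\leq1$, it follows that $s_j\vee t_j\leq C_0$ for all $j$. Hence
\[
\int vK_{1:n}f_\by\,\vartheta^n(d\by)=v(u_n)\leq C_0\|v\|_*.
\]
We take $f_\by$ to be the first $f\in\calD$ with $vK_{1:n}f\geq\|vK_{1:n}\|_*-\eta$, and let $\eta\downarrow0$. \qed

\medskip
Since $1\in\calD$, Proposition \ref{prop:bound} and \eqref{eq:G1} show that, for $\mu\in\calP_V$,
\begin{equation}\label{eq:Qmix}
\|Q_{\mu P^k}-Q_\pi\|_{\TV}=\sup_n\int|(\mu P^k-\pi)K_{1:n}1|\,d\vartheta^n\leq C_0C_1\mu(V)e^{-\gamma k}.
\end{equation}
We shall also use the following fact. If $p$ is a seminorm on $\calM_V$ with $p\leq M\|\cdot\|_*$, and $x\mapsto p(\delta_x)$ is Borel, then
\begin{equation}\label{eq:semi}
\|x\mapsto p(\delta_x)\|\leq M.
\end{equation}
This holds because $\|\delta_x\|_*\leq V(x)$ and $\|\delta_x-\delta_{x'}\|_*\leq d(x,x')(V(x)\vee V(x'))$.

\subsection*{Proof of Proposition \ref{prop:unif}}

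Fix $\varepsilon>0$. By \eqref{eq:PF} and Observation \ref{obs}, there are $m$ and a rank one field $Jv=v(h)b$ on $\calY^m$ such that
\[
q(x):=\int\|(I-J)(\delta_xK_{1:m})\|_*\,d\vartheta^m
\]
satisfies $\pi(q)\leq\varepsilon$. Proposition \ref{prop:bound} and \eqref{eq:semi} give $\|q\|\leq3C_0$.

Let $n=k+m$, and regard $J$ as a rank one field on $\calY^n$ which depends only on the last $m$ coordinates. Given any measurable family $f'_\by\in\calD$, put $f_\by:=f'_\by-b_\by(f'_\by)h_\by$. Then $\|f_\by\|\leq3$, and $w(f_\by)=((I-J_\by)w)(f'_\by)$ for all $w\in\calM_V$. Define $u_j$, $s_j$ and $t_j$ from this family as in \eqref{eq:uj}.

The previous proof gives $s_m\leq3C_0$. By the definition of $q$ we have $|u_m|\leq q$, and so $|u_{m+i}|\leq P^iq$. By \eqref{eq:G1},
\[
t_{m+i}\leq\varepsilon+3C_0C_1e^{-\gamma i},\qquad0\leq i\leq k.
\]
Inserting this into \eqref{eq:rec}, we find that
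\[
s_{m+k}\leq3C_0\alpha^k+(L+C_1)\sum_{i=0}^{k-1}\alpha^{k-1-i}\big(\varepsilon+3C_0C_1e^{-\gamma i}\big).
\]
We may therefore choose $k$, independently of the family $(f'_\by)$, so that $\|u_n\|\leq2C_0\varepsilon$. Then
\[
\int\big((I-J)(vK_{1:n})\big)(f'_\by)\,\vartheta^n(d\by)=v(u_n)\leq2C_0\varepsilon\|v\|_*.
\]
Optimising over $(f'_\by)$ as before gives $\int\|(I-J)(vK_{1:n})\|_*\,d\vartheta^n\leq2C_0\varepsilon\|v\|_*$. The constant $C_0$ does not depend on $\varepsilon$. The choice $\varepsilon=2^{-12}C_0^{-4}$ thus yields \eqref{eq:R2}, with $n$ in place of $m$. \qed

\subsection*{Proof of Proposition \ref{prop:discard}}

For $j<n$ put $U_{j,n}:=\E_\pi[f(X_n)\mid X_j,Y_{j+1:n}]$. By the Markov property,
\[
U_{-i,0}=\E_\pi\big[f(X_0)\,\big|\,(X_j)_{j\leq-i},\,(Y_j)_{j\leq0}\big].
\]
This is a bounded reversed martingale in $i$, so it converges in $L^1$. By stationarity, $U_{0,n}-U_{k,n}\to0$ in $L^1(\Pm_\pi)$ as $n\to\infty$.

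Define $\Pm'$ by $d\Pm'/d\Pm_\pi=\prod_{j=1}^kg(X_j,Y_j)^{-1}$. By Assumption \ref{N}, this is a probability measure equivalent to $\Pm_\pi$. It does not depend on $n$. A uniformly bounded sequence therefore tends to $0$ in $L^1(\Pm')$ if and only if it does so in $L^1(\Pm_\pi)$.

Under $\Pm'$ the pair $(X,(Y_j)_{j>k})$ keeps its law, and $Y_{1:k}$ is independent of it. Also $U_{k,n}=\E_\pi[f(X_n)\mid X_0,X_k,Y_{k+1:n}]$. It follows that
\[
\E'[U_{k,n}\mid X_0,Y_{1:n}]=\E_\pi[f(X_n)\mid X_0,Y_{k+1:n}]=:U'_n.
\]
Since $U_{0,n}$ is a function of $(X_0,Y_{1:n})$, we get
\[
\E'|U_{0,n}-U'_n|\leq\E'|U_{0,n}-U_{k,n}|\to0.
\]
Hence $\E_\pi|U_{0,n}-U'_n|\to0$. Now let $U''_n:=\E_\pi[f(X_n)\mid Y_{k+1:n}]$, which is a function of $Y_{1:n}$. Then
\[
\rho_f(0,n)=\E_\pi\big|U_{0,n}-\E_\pi[U_{0,n}\mid Y_{1:n}]\big|\leq2\E_\pi|U_{0,n}-U''_n|\leq2\E_\pi|U_{0,n}-U'_n|+2\rho_f(k,n).
\]
This proves \eqref{eq:discard}.

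For \eqref{eq:gap}, put $\lambda_x:=\delta_xP^k$. We have
\[
\rho_f(k,k+n)=\iint Z^{\lambda_x}_n\,|\Pi^{\lambda_x}_n(f)-\Pi^\pi_n(f)|\,d\vartheta^n\,\pi(dx),
\]
and the integrand equals $|v_xK_{1:n}(f-\Pi^\pi_n(f))|$. \qed

\subsection*{Proof of Proposition \ref{prop:PF} in setting (TV)}

\noindent\underline{Step 1}

The reversed sequence $(X_{-n},Y_{-n})$ is again a stationary hidden Markov model. Its observation density is $g$, and its signal has the adjoint kernel $\tilde P$, given by $\pi(dx)P(x,dx')=\pi(dx')\tilde P(x',dx)$. We have
\[
\beta_k:=\int\|\delta_x\tilde P^k-\pi\|_{\TV}\,\pi(dx)=\int\|\delta_xP^k-\pi\|_{\TV}\,\pi(dx),
\]
because both sides are the total variation distance between the law of $(X_0,X_k)$ and $\pi\otimes\pi$. By \eqref{eq:G1}, $\beta_k\to0$.

We apply Proposition \ref{prop:discard} to the reversed model. For that model the right side of \eqref{eq:gap} is at most $2\|f\|_\infty\beta_k$. Letting $k\to\infty$ in \eqref{eq:discard} and shifting time, we obtain for every bounded Borel $f$ that
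\begin{equation}\label{eq:revforget}
\E_\pi\big|\E_\pi[f(X_1)\mid X_n,Y_{1:n-1}]-\E_\pi[f(X_1)\mid Y_{1:n-1}]\big|\to0.
\end{equation}

\medskip\noindent\underline{Step 2}

Let $R=R_\by$ be the conditional law of $X_0$ given $X_n$ and $Y_{1:n}=\by$ under $\Pm_\pi$. It satisfies \eqref{eq:reverse} for almost every $\by$. For bounded Borel $f$ we thus have
\begin{equation}\label{eq:transport}
(f\pi)K_{1:n}=(Rf)\cdot\pi K_{1:n},\qquad|Rf|\leq\|f\|_\infty.
\end{equation}
Given $X_1$, the variable $X_0$ is independent of $(X_n,Y_{1:n})$. Given $X_n$, the variable $Y_n$ is independent of all the others. Hence
\[
R_{Y_{1:n}}f(X_n)=\E_\pi[\tilde Pf(X_1)\mid X_n,Y_{1:n-1}].
\]
By \eqref{eq:revforget}, there are uniformly bounded functions $c_n$ on $\calY^n$ such that $R_{Y_{1:n}}f(X_n)-c_n(Y_{1:n})\to0$ in probability.

Consider the seminorms
\[
p_n(v):=\int\dist(vK_{1:n},\Rm\,\pi K_{1:n})\,d\vartheta^n.
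\]
The variables $V(X_n)$ are identically distributed and integrable, so \eqref{eq:transport} gives
\[
p_n(f\pi)\leq\E_\pi\big[V(X_n)\,|R_{Y_{1:n}}f(X_n)-c_n(Y_{1:n})|\big]\to0.
\]
By Proposition \ref{prop:bound}, $p_n\leq C_0\|\cdot\|_*$. Bounded functions are dense in $L^1(V\pi)$. Therefore $p_n(v)\to0$ for every $v\in\calM_V$ with $v\ll\pi$.

\medskip\noindent\underline{Step 3}

Fix $k$ and $x$, and let $E$ be a $\pi$-null Borel set carrying the singular part of $P^k(x,\cdot)$. Since $\delta_xK_{1:k}\ll P^k(x,\cdot)$, the restriction of $\delta_xK_{1:k}$ to $\chi\setminus E$ is absolutely continuous with respect to $\pi$. By Step 2, dominated convergence and \eqref{eq:G1},
\[
\limsup_{n\to\infty}\int p_n(\delta_xK_{1:k})\,d\vartheta^k\leq C_0P^k(V\Ind_E)(x)\leq C_0C_1e^{-\gamma k}V(x).
\]
The integral on the left is at most $C_0C_1V(x)$ for all $n$. It is the inner integral in \eqref{eq:PF} for $m=k+n$ and $a=\pi K_{k+1:k+n}$. Integrating against $\pi$ and using the reverse Fatou lemma, we see that the infimum in \eqref{eq:PF} is at most $C_0C_1\pi(V)e^{-\gamma k}$. It remains to let $k\to\infty$. \qed

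\subsection*{Proof of Proposition \ref{prop:PF} in setting (W)}

Here the reversed signal may be deterministic, and we apply Proposition \ref{prop:discard} to the original model. Let $f$ be bounded with $\|f\|\leq1$. By Proposition \ref{prop:bound} and \eqref{eq:G1}, the right side of \eqref{eq:gap} is at most $C_0C_1(1+\|f\|_\infty)\pi(V)e^{-\gamma k}$. Letting $k\to\infty$ in \eqref{eq:discard} gives $\rho_f(0,n)\to0$.

Fix $\varepsilon>0$ and a compact set $E$ with $\pi(V\Ind_{\chi\setminus E})\leq\varepsilon$. By the Arzel\`a--Ascoli theorem, there are $f_1,\ldots,f_r$ in the unit ball of $\|\cdot\|$ such that every $f$ in this ball is within $\varepsilon$ of some $f_i$ on $E$. Truncating at $\pm\sup_EV$, we may take the $f_i$ bounded. Then $|f-f_i|\leq\varepsilon+2V\Ind_{\chi\setminus E}$ on $\chi$. Under $\Pm_\pi$, both $\Pi^{X_0}_n$ and $\Pi^\pi_n$ have mean $\pi$. Hence
\[
\E_\pi\|\Pi^{X_0}_n-\Pi^\pi_n\|_*\leq\sum_{i=1}^r\rho_{f_i}(0,n)+6\varepsilon,
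\]
and the left side tends to $0$. This implies \eqref{eq:PF}, because
\begin{equation}\label{eq:L1PF}
\iint\dist(\delta_xK_{1:n},\Rm\,\Pi^\pi_n)\,d\vartheta^n\,\pi(dx)\leq\iint\|\delta_xK_{1:n}-Z^x_n\Pi^\pi_n\|_*\,d\vartheta^n\,\pi(dx)=\E_\pi\|\Pi^{X_0}_n-\Pi^\pi_n\|_*.
\end{equation}
\qed

\subsection*{Proof of Proposition \ref{prop:equiv}}

As $Q_\lambda=\int Q_x\lambda(dx)$, it suffices to show that $Q_\nu\ll Q_\mu$ for all $\mu,\nu\in\calP_V$. Weighting $\Pm_\mu$ by $\prod_{j=1}^kg(X_j,Y_j)^{-1}$ shows that $Q_\mu$ is equivalent to $\vartheta^k\otimes Q_{\mu P^k}$, and likewise for $\nu$.

Suppose that $Q_\mu(A)=0$. Let $A_k$ be the set of sequences $\mathbf z$ for which $\vartheta^k\{\by:(\by,\mathbf z)\in A\}>0$. Then $Q_{\mu P^k}(A_k)=0$. The set $A\setminus(\calY^k\times A_k)$ is null for $\vartheta^k\otimes Q_{\nu P^k}$, and hence for $Q_\nu$. Therefore
\[
Q_\nu(A)\leq Q_{\nu P^k}(A_k)\leq\|Q_{\nu P^k}-Q_{\mu P^k}\|_{\TV},
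\]
which tends to $0$ by \eqref{eq:Qmix}. \qed

\subsection*{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:self}}

Under the hypotheses of Theorem \ref{thm:main}, Propositions \ref{prop:unif} and \ref{prop:PF} give Assumption \ref{R}. The theorem then follows from Theorem \ref{thm:rank} and Proposition \ref{prop:equiv}.

For Theorem \ref{thm:self}, note that
\[
\|\Pi^{X_0}_n-\Pi^\pi_n\|_*\leq\E_\pi[V(X_n)\mid X_0,Y_{1:n}]+\E_\pi[V(X_n)\mid Y_{1:n}].
\]
The right side is uniformly integrable, so the assumed convergence holds in $L^1$. Inequality \eqref{eq:L1PF} is valid in both settings and does not use Assumption \ref{N}, so \eqref{eq:PF} holds. We conclude by Proposition \ref{prop:unif} and Theorem \ref{thm:rank}. \qed

\begin{rmk}
Consider Theorem \ref{thm:main} in setting (TV), with $\mu=f\pi$ and $f$ bounded. By \eqref{eq:transport} and Proposition \ref{prop:equiv}, the density $d\Pi^\mu_n/d\Pi^\pi_n=(Z^\pi_n/Z^\mu_n)Rf$ is almost surely bounded uniformly in $n$. By interpolation it converges to $1$ exponentially fast in $L^p(\Pi^\pi_n)$, for every $p<\infty$. The case $p=\infty$, which is the subject of \cite{Tough}, needs more than geometric ergodicity. It fails for a Gaussian autoregression with $g=1$ and $f=2\,\Ind_{(0,\infty)}$.
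\end{rmk}

\subsection*{Proof of Corollary \ref{cor:erg}}

Let $r_n(x):=\E_x\|\Pi^x_n-\Pi^\pi_n\|_{\BL}$. This is the value at $\delta_x$ of the seminorm
\[
v\mapsto\int\|vK_{1:n}-(vK_{1:n}1)\Pi^\pi_n\|_{\BL}\,d\vartheta^n,
\]
which is at most $2C_0\|v\|_*$. So $\|r_n\|\leq2C_0$ by \eqref{eq:semi}. By \eqref{eq:mean}, $\pi(r_n)\leq2C\pi(V)e^{-cn}$.

The measure $\Pi^\mu_{k+n}$ is the $\Pm_\mu$-conditional expectation of $\Pi^{X_k}_n(Y_{k+1:k+n})$ given $Y_{1:k+n}$. Jensen's inequality and \eqref{eq:G1} give
\[
\E_\mu\|\Pi^\mu_{k+n}-\Pi^\pi_n(Y_{k+1:k+n})\|_{\BL}\leq\mu P^kr_n\leq\pi(r_n)+2C_0C_1\mu(V)e^{-\gamma k}.
\]
In the same way, $\E_\pi\|\Pi_\infty-\Pi^\pi_n(Y_{-n+1:0})\|_{\BL}\leq\pi(r_n)$. The laws of $Y_{k+1:k+n}$ under $\Pm_\mu$ and of $Y_{-n+1:0}$ under $\Pm_\pi$ are compared by \eqref{eq:Qmix}. Altogether,
\[
\big|\E_\mu\Psi(\Pi^\mu_{k+n})-\E_\pi\Psi(\Pi_\infty)\big|\leq2\pi(r_n)+3C_0C_1\mu(V)e^{-\gamma k}.
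\]
The corollary follows on taking $k\in\{n,n+1\}$. \qed

\section{Hidden Markov models on finite state spaces}\label{sec:finite}

Let $\chi$ and $\calY$ be finite, and let $P$ and $g$ be arbitrary. This includes every function of a stationary finite Markov chain. We work under $\Pm_\pi$, writing $H$ for Shannon entropy and $\mathfrak h$ for the entropy rate of $(Y_n)$. There is in general no closed formula for $\mathfrak h$, and it is approximated using Birch's bounds \cite{Bir},
\[
H(Y_{n+1}\mid X_0,Y_{1:n})\leq\mathfrak h\leq H(Y_{n+1}\mid Y_{1:n}).
\]
Birch proved that these converge exponentially fast under a positivity condition, and Travers \cite{Tra} did so under the weaker condition of path-mergeability. No condition is needed. In particular the filter may be unstable, as in Kaijser's example.

\begin{theo}\label{thm:finite}
For every finite hidden Markov model there are $c>0$ and $C<\infty$ such that
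\[
H(Y_{n+1}\mid Y_{1:n})-H(Y_{n+1}\mid X_0,Y_{1:n})\leq Ce^{-cn}\qquad\text{for all }n\geq0.
\]
\end{theo}

\subsection*{Proof of Theorem \ref{thm:finite}}

After discarding states, we may suppose that $\pi$ has full support. We take $V=1$, and let $\calD$ consist of the functions $x\mapsto\E_x[\sigma(Y_{1:k})]$, with $k\geq0$ and $\sigma:\calY^k\to\{-1,1\}$. Then $\|v\|_*=\|Q_v\|_{\TV}$. We have
\[
Q_v(d\by,d\mathbf z)=\vartheta^n(d\by)\,Q_{vK_{1:n}}(d\mathbf z),
\]
so \eqref{eq:R1} holds with $C_0=1$.

Fix $x$, and let $\ell_m:=\Pm_\pi(X_0=x\mid Y_{1:m})/\pi(\{x\})$. This bounded martingale converges to $\ell_\infty=dQ_x/dQ_\pi$. The seminorms $p_m(v):=\int\dist(vK_{1:m},\Rm\,\pi K_{1:m})\,d\vartheta^m$ therefore satisfy
\[
p_m(\delta_x)\leq\int\|\delta_xK_{1:m}-\ell_m\,\pi K_{1:m}\|_*\,d\vartheta^m=\E_\pi|\ell_\infty-\ell_m|\to0.
\]
As $p_m\leq\|\cdot\|_*$, they are well defined on the quotient of $\calM_V$ by $\{v:\|v\|_*=0\}$. This quotient is a finite-dimensional normed space spanned by the $\delta_x$, so $p_m\to0$ uniformly on its unit ball. Observation \ref{obs} now gives \eqref{eq:R2} for large $m$.

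By Theorem \ref{thm:rank}, $\E_\pi\|\Pi^{X_0}_n-\Pi^\pi_n\|_*$ decays exponentially. The seminorm here is the total variation distance between the conditional laws of $(Y_j)_{j>n}$ given $(X_0,Y_{1:n})$ and given $Y_{1:n}$. Entropy is H\"older continuous with exponent $1/2$ on the probability vectors on $\calY$, so Jensen's inequality completes the proof. \qed

\section{Continuous-time signals observed in white noise}\label{sec:cts}

Let $(X_t)_{t\geq0}$ be a Markov process on $\chi$ with c\`adl\`ag paths and Borel transition semigroup $(P_t)$. We observe
\[
Y_t=\int_0^th(X_s)\,ds+W_t,
\]
where $h:\chi\to\Rm^p$ is continuous and $W$ is an independent Brownian motion. This is the model of \cite{Kun,OP}. We place no growth condition on $h$. We write $\Pi^\mu_t$ for a weakly right-continuous version of the filter.

\begin{theo}\label{thm:cts}
Suppose that $\pi$ is stationary, that $\pi(V)<\infty$, and that $|P_tf-\pi(f)|_V\leq C_1e^{-\gamma t}|f|_V$ for all $t\geq0$ and all Borel $f$ with $|f|_V<\infty$. Then there is $c>0$ such that, for all $\mu,\nu\in\calP_V$ and every initial law $\lambda$,
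\[
\limsup_{t\to\infty}\frac1t\log\|\Pi^\mu_t-\Pi^\nu_t\|_{\TV}\leq-c\qquad\Pm_\lambda\text{-almost surely}.
\]
\end{theo}

\subsection*{Proof of Theorem \ref{thm:cts}}

The segments $\xi_n:=(X_{n-1+s})_{0\leq s\leq1}$ form a Markov chain on Skorokhod space, where $\xi_0$ is the constant path at $X_0$. Call its kernel $\hat P$, and put $\hat V(\xi):=V(\xi(1))$. If $|f|\leq\hat V$, then $\bar f(x):=\E_xf(\xi_1)$ satisfies $|\bar f|\leq P_1V\leq(C_1+\pi(V))V$, and $\hat P^nf(\xi)=P_{n-1}\bar f(\xi(1))$. Hence Assumption \ref{G} holds in setting (TV).

The observations $(Y_{n-1+s}-Y_{n-1})_{0\leq s\leq1}$ are conditionally independent given the signal. By the Cameron--Martin theorem, their conditional laws are equivalent to Wiener measure. Choosing a jointly measurable, strictly positive version of the density gives Assumption \ref{N}. Theorem \ref{thm:main} now proves the claim along integer times.

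For $t\in[n,n+1]$ let $\Lambda_t(x)$ be the likelihood of $(Y_s-Y_n)_{n\leq s\leq t}$ given $X_n=x$. Bayes' formula gives
\[
\|\Pi^\mu_t-\Pi^\nu_t\|_{\TV}\leq2\,\frac{|\Pi^\mu_n-\Pi^\nu_n|(\Lambda_t)}{\Pi^\mu_n(\Lambda_t)}.
\]
Given the observations up to time $n$, the right side is a constant multiple of a likelihood ratio. It is thus a non-negative $\Pm_\mu$-supermartingale in $t$, started from $2\|\Pi^\mu_n-\Pi^\nu_n\|_{\TV}$. By the maximal inequality and the Borel--Cantelli lemma, its supremum over rational $t\in[n,n+1]$ is at most $2n^2\|\Pi^\mu_n-\Pi^\nu_n\|_{\TV}$ for all large $n$. This holds almost surely under $\Pm_\mu$, and hence under $\Pm_\lambda$ by Proposition \ref{prop:equiv}. Right-continuity and the weak lower semicontinuity of $\|\cdot\|_{\TV}$ extend the bound on $\|\Pi^\mu_t-\Pi^\nu_t\|_{\TV}$ to all $t\in[n,n+1)$. \qed

\section{The two-dimensional stochastic Navier--Stokes equations}\label{sec:NS}

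Let $\chi$ be the space of mean-zero square-integrable functions on the two-dimensional torus, with norm $|\cdot|$ and real Fourier basis $(e_k)$. We consider the vorticity equation
\begin{equation}\label{eq:NS}
d\omega_t=\big(\kappa\Delta\omega_t-(\mathcal K\omega_t)\cdot\nabla\omega_t\big)dt+\sum_{k\in\mathcal Z}q_ke_k\,dW^k_t,
\end{equation}
where $\kappa>0$, $\mathcal K$ is the Biot--Savart operator, and the $q_k$ are non-zero. The set $\mathcal Z\subset\Zm^2\setminus\{0\}$ is finite and symmetric, generates $\Zm^2$, and contains two elements of different lengths. Four forced modes suffice, whatever the viscosity. Hairer and Mattingly \cite{HM06} proved that \eqref{eq:NS} has a unique stationary distribution $\pi$.

Fix any $\tau>0$ and any Lipschitz map $h:\chi\to\Rm^p$, such as finitely many Fourier modes or local averages of the velocity. We take
\[
X_n=\omega_{n\tau},\qquad Y_n=h(X_n)+\zeta_n,
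\]
where the $\zeta_n$ are i.i.d.\ non-degenerate Gaussian vectors independent of the signal. Stability without a rate was obtained for the stochastic Navier--Stokes equations in \cite{TvH}. We work in setting (W), with $d(x,x')=|x-x'|$ and $V(x)=V_\eta(x):=e^{\eta|x|^2}$.

\begin{theo}\label{thm:NS}
For all sufficiently small $\eta>0$, this model satisfies Assumptions \ref{G} and \ref{N}. Hence \eqref{eq:as}, \eqref{eq:mean} and the conclusion of Corollary \ref{cor:erg} hold.
\end{theo}

\subsection*{Proof of Theorem \ref{thm:NS}}

With $\vartheta$ the law of $\zeta_1$, Assumption \ref{N} and \eqref{eq:G3} are immediate. The process $\tau\omega_{\tau t}$ solves \eqref{eq:NS} with viscosity $\tau\kappa$ and coefficients $\tau^{3/2}q_k$, so we may take $\tau=1$.

We use three estimates of Hairer and Mattingly, from \cite[Theorem 1.1 and Section 5]{HM08} (see also \cite[Section 4]{HM06}). Let $f$ be a bounded $C^1$ function with bounded derivative. There is $\eta_0>0$ such that, for each $\eta\in(0,\eta_0]$, we have $\pi(V_\eta)<\infty$, and there are $C<\infty$, $\gamma>0$ and $\theta\in(0,1)$ with
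\begin{equation}\label{eq:HM1}
P^nV_\eta\leq CV_\eta^\theta,\qquad|P^nf-\pi(f)|\leq Ce^{-\gamma n}V_\eta\,\sup\frac{|f|+|Df|}{V_\eta},\qquad n\geq1.
\end{equation}
Moreover, for all $\eta'>0$ and $a>0$ there is $C'<\infty$ with
\begin{equation}\label{eq:HM2}
|DPf|\leq V_{\eta'}\Big(C'\sqrt{P(f^2)}+a\sqrt{P(|Df|^2)}\Big).
\end{equation}
The constants do not depend on $f$.

Let $V=V_\eta$ with $2\eta\leq\eta_0$. The maximum of $V$ over a line segment is attained at an endpoint, so $[f]=\sup|Df|/V$ for differentiable $f$. Thus \eqref{eq:HM1} gives \eqref{eq:G1} for $f$ as above. Let $C$ and $\theta$ be the constants in \eqref{eq:HM1} corresponding to $2\eta$, so that $\sqrt{P(V^2)}\leq\sqrt C\,V^\theta$. Taking $\eta'=(1-\theta)\eta$ and $a=1/(2\sqrt C)$ in \eqref{eq:HM2}, we obtain
\[
[Pf]\leq\tfrac12[f]+C'\sqrt C\,|f|_V,
\]
which is \eqref{eq:G2}.

It remains to pass to a general $f$ with $\|f\|<\infty$. Let $\mathsf p_j$ be the orthogonal projection onto the first $j$ Fourier modes, and $\mathsf r_j$ the nearest-point projection onto the ball of radius $j$. Let $U_j$ have a smooth density supported in the unit ball of $\mathsf p_j\chi$. We put
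\[
\Phi_j(x):=\mathsf r_j\big((1-j^{-1})\mathsf p_jx+j^{-1}U_j\big),\qquad f_j(x):=\E f(\Phi_j(x)).
\]
Each $f_j$ is smooth and bounded with bounded derivative, and $f_j\to f$ pointwise. The map $\Phi_j$ is $1$-Lipschitz, and $|\Phi_j(x)|^2\leq|x|^2+j^{-1}$ by convexity. Hence $|f_j|_V\leq e^{\eta/j}|f|_V$ and $[f_j]\leq e^{\eta/j}[f]$. By dominated convergence, $P^nf_j\to P^nf$ pointwise and $\pi(f_j)\to\pi(f)$. So \eqref{eq:G1} and \eqref{eq:G2} pass to the limit. \qed

\section{Appendix}

\subsection*{Proof of Lemma \ref{lem:D}}

In setting (TV) we take $\pm1$ together with the functions $V(\Ind_A-\Ind_{\chi\setminus A})$, where $A$ ranges over a countable algebra generating the Borel sets. A Hahn set for $v$ can be approximated from this algebra with respect to the finite measure $V|v|$, which proves the claim.

In setting (W) the unit ball of $\|\cdot\|$ is pointwise bounded and equicontinuous, since $V$ is continuous. On this ball, pointwise convergence is therefore equivalent to convergence on a countable dense subset of $\chi$, and is a separable metrisable topology. We take for $\calD$ a countable dense symmetric subset containing $1$. The claim follows by dominated convergence. \qed

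\end{document}
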